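\documentclass[11pt]{article}
\usepackage[a4paper, total={17cm,25cm}]{geometry}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newenvironment{proof}[1][Proof]{\noindent\textit{#1.} }{\hfill$\Box$\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}

\title{Isoperiodic families of billiard polygons and Ivrii's conjecture
for piecewise algebraic tables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

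\maketitle

\begin{abstract}
Ivrii's conjecture asserts that periodic billiard trajectories form a set of
measure zero. We study it for piecewise algebraic tables, for all periods and
in all dimensions. In hyperbolic space, we prove it for every such table. In
Euclidean space, we prove it whenever the leading form of the equation of the
boundary is not divisible by the sum of the squares of the coordinates. Thus it
holds for all affine images of any piecewise algebraic table, with at most
finitely many exceptions up to similarity. We also prove it for all planar tables
bounded by segments and circular arcs, or by segments and arcs of one
non-singular algebraic curve. On the sphere, we show that an open set of periodic
trajectories in a piecewise algebraic table has length in $\pi\mathbb{Z}$.
Applications to the two-term Weyl law and to Plakhov's invisibility conjecture
are given.

\emph{AMS subclass:} 37C83, 14P05, 35P20
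\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

It has been known since Poncelet that closed billiard trajectories within an
ellipse come in one-parameter families. Whether closed trajectories can be so
abundant as to fill a set of positive measure in the phase space is a much younger
question. Ivrii \cite{Ivr} conjectured in 1980 that this never happens in a
Euclidean domain, and proved that the two-term Weyl asymptotics for the Laplacian
would follow. The same question is asked in hyperbolic space, while on the sphere
there are simple counterexamples, see \cite{BKNZ}.

Here we consider tables whose boundary lies in a real algebraic hypersurface
$F=0$. They may be non-convex or multiply connected, and they may have corners. We
prove that periodic trajectories have measure zero:
\begin{itemize}
\item for every such table in the hyperbolic space $\mathbb{H}^n$
(Theorem \ref{th:hyperbolic});
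\item for every such table in $\R^n$ for which the leading form of $F$ is not
divisible by the Euclidean quadratic form (Theorem \ref{th:euclid});
\item for every table in $\R^2$ bounded by segments and circular arcs
(Theorem \ref{th:circles}), or by segments and arcs of one non-singular projective
curve (Corollary \ref{cor:smooth}).
\end{itemize}
The Euclidean piecewise algebraic case is not settled completely.
Remark \ref{rem:open} describes what is left.

Our starting point is an idea from the work of Dragovi\'c and Radnovi\'c \cite{DR}
on isoperiodic families of Poncelet polygons. A closure condition that holds for
infinitely many conics of a pencil is an identity in the complex parameter of the
pencil, and they restrict the possible periods by examining what this forces at
the degenerate conics. We apply this idea to the pencil of quadrics $\ip vv=t$ in
the space of velocities. Its degenerate member $t=0$ is the isotropic cone, along
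which all lengths vanish. The perimeter is constant in a family of closed
trajectories, so it can be evaluated at $t=0$. The value obtained is zero, which is
impossible for a real trajectory.

Let us compare this with the earlier results known to us. For general tables, the
conjecture is proved for period three, by Rychlik \cite{Ryc} and Stojanov
\cite{Sto} in the plane and by Vorobets \cite{Vor} in $\R^n$, and for period four
in the plane, by Glutsyuk and Kudryashov \cite{GK}. Period three in the hyperbolic
plane and on the two-dimensional sphere is treated in \cite{BKNZ}. For all periods,
the conjecture is known for generic smooth tables \cite{PS} and for some special
classes, such as convex analytic tables, polyhedra, and tables with concave walls,
see \cite{SV}. Weinreich \cite{Wei1,Wei2} studied billiards as algebraic
correspondences and proved the conjecture for a generic plane algebraic curve.

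The closest work is that of Glutsyuk \cite{Glu1}, from which we take the use of
isotropic limits of complex trajectories. He proved the conjecture for \emph{odd}
periods and \emph{plane} algebraic mirrors that avoid the circular points, by
observing that the two isotropic directions must alternate. For even periods, the
complex version of the conjecture is false: confocal conics give open sets of
closed complex quadrilaterals \cite{Glu2}. The new point here is that the signed
perimeter separates such families from real ones, for any period and in any
dimension.

Section \ref{sec:polygons} introduces isoperiodic families of billiard polygons and
expresses their perimeter algebraically. In Section \ref{sec:degeneration}, we
construct the degenerate member of such a family and prove the main theorems.
Section \ref{sec:circular} deals with two classes of plane mirrors through the
circular points, each of which requires a further argument. In Section
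\ref{sec:applications}, we derive the consequences for spectral asymptotics and
for invisibility.

\section{Billiard polygons and their perimeter}\label{sec:polygons}

Let $n\ge2$, and let $\X$ be the space of constant curvature
$\kappa\in\{0,1,-1\}$. For $\kappa=0$, it is $\R^n$ with the standard scalar
product $\ip\cdot\cdot$. For $\kappa=1$, it is the sphere $\ip xx=1$ in
$\R^{n+1}$. For $\kappa=-1$, it is one sheet of the hyperboloid $\ip xx=-1$ in
the Minkowski space $\R^{n,1}$.

We extend $\ip\cdot\cdot$ bilinearly to vectors over any field containing $\R$.
The complexification $X$ of $\X$ is $\C^n$ for $\kappa=0$, and the quadric
$\ip xx=\kappa$ in $\C^{n+1}$ otherwise. Its tangent space $T_x$ is $\C^n$ or
$x^\perp$, respectively. The form is non-degenerate on each $T_x$, and positive
definite on the real tangent spaces of $\X$.

\begin{definition}\label{def:table}
A \emph{piecewise algebraic table} is an open set $\Omega\subset\X$ whose boundary
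lies in the zero set of a non-zero square-free real polynomial $F$. For
$\kappa\ne0$, we take $F$ homogeneous and not divisible by $\ip xx$. The
irreducible real factors of $F$, as well as their zero sets, are called
\emph{mirrors}.
\end{definition}

Every open semialgebraic subset of $\X$ is such a table. The requirements for
$\kappa\neq0$ are not restrictive: the cone over the boundary lies in the zero set
of a homogeneous polynomial, and a factor $\ip xx$ has no zeros on $\X$.

A point of $\X$ is \emph{regular} if $F=0$ and $\nabla F\ne0$ there, the gradient
being taken with respect to $\ip\cdot\cdot$. A regular point $x$ lies on exactly one
mirror $f$, and $\nabla f(x)\in T_x$ is a non-zero normal to that mirror. For
$\kappa\ne0$, this uses Euler's identity. The other zeros of $F$ form a set of
dimension at most $n-2$. As usual, we disregard the trajectories that meet this set
or touch a mirror, since they have measure zero.

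It will be convenient to allow sides of negative length, and sides that cross
mirrors.

\begin{definition}\label{def:polygon}
A \emph{billiard line with $k$ sides} consists of regular points $x_0,\dots,x_k$,
non-zero real vectors $v_j\in T_{x_j}$, and real numbers
$\ell_0,\dots,\ell_{k-1}$, such that for $0\le j<k$:
\begin{itemize}
\item the geodesic leaving $x_j$ with velocity $v_j$ reaches $x_{j+1}$ after the
signed distance $\ell_j$, with a velocity $w_j$ transversal to the mirror;
\item $v_{j+1}$ is the reflection of $w_j$ in that mirror.
\end{itemize}
If $(x_k,v_k)=(x_0,v_0)$, it is a \emph{billiard polygon}, with \emph{perimeter}
$L=\ell_0+\dots+\ell_{k-1}$.
\end{definition}

A periodic trajectory in $\Omega$ is a billiard polygon with all $\ell_j>0$. We do
not normalise the speed. Its square
$$
t=\ip{v_j}{v_j}
$$
does not depend on $j$, and it will serve as the parameter of the pencil.

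\begin{definition}\label{def:family}
An \emph{isoperiodic family} is a real-analytic family of billiard polygons with $k$
sides, parametrised by $(x_0,v_0)\in U$. Here $U$ is a non-empty connected open
subset of the $(2n-1)$-dimensional manifold of all pairs $(x,v)$ with $x$ regular
and $v$ tangent to $\X$ at $x$.
\end{definition}

The next two lemmas are standard.

\begin{lemma}\label{lem:measure}
Let $W\subset\R^k$ be open. If there is no isoperiodic family with
$(\ell_0,\dots,\ell_{k-1})\in W$, then the initial pairs $(x_0,v_0)$ of billiard
polygons with $(\ell_0,\dots,\ell_{k-1})\in W$ form a set of measure zero.
\end{lemma}
\begin{proof}
By transversality and the implicit function theorem, billiard lines with side
lengths in $W$ form a real-analytic manifold, on which $(x_0,v_0)$ are local
coordinates. Cover it by countably many connected charts. In each chart, the
condition $(x_k,v_k)=(x_0,v_0)$ is analytic. So it holds either on a set of measure
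zero or identically, and in the latter case the chart is an isoperiodic family.
\end{proof}

\begin{lemma}\label{lem:constant}
The perimeter is constant in an isoperiodic family.
\end{lemma}
\begin{proof}
The first variation formula gives
$\sqrt t\,d\ell_j=\ip{w_j}{dx_{j+1}}-\ip{v_j}{dx_j}$. Hence
$\sqrt t\,dL=\sum_j\ip{w_j-v_{j+1}}{dx_{j+1}}$. Each term vanishes, because
$w_j-v_{j+1}$ is normal to the mirror along which $x_{j+1}$ moves.
\end{proof}

Now we write the motion in algebraic form. Set
$$
(a_j,b_j)=\Big(1,\frac{\ell_j}{\sqrt t}\Big),\qquad
\Big(\cos\ell_j,\frac{\sin\ell_j}{\sqrt t}\Big),\qquad
\Big(\cosh\ell_j,\frac{\sinh\ell_j}{\sqrt t}\Big)
$$
for $\kappa=0,1,-1$, respectively, and let $f_j$ be the mirror containing $x_j$.
Then:
\begin{gather}
x_{j+1}=a_jx_j+b_jv_j,\qquad w_j=-\kappa t\,b_jx_j+a_jv_j,\qquad
a_j^2+\kappa t\,b_j^2=1,\label{eq:flight}\\
v_{j+1}=w_j-2\frac{\ip{w_j}{N}}{\ip NN}N,\qquad N=\nabla f_{j+1}(x_{j+1}).
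\label{eq:reflection}
\end{gather}
For $\kappa=0$, the perimeter satisfies
\begin{equation}\label{eq:flat}
L^2=t\,(b_0+\dots+b_{k-1})^2.
\end{equation}
For $\kappa=\pm1$, the addition formulas give
\begin{equation}\label{eq:curved}
\prod_{j=0}^{k-1}
\begin{pmatrix}a_j&b_j\\-\kappa t\,b_j&a_j\end{pmatrix}
=\begin{pmatrix}A&*\\ *&A\end{pmatrix},
\qquad
A=\begin{cases}\cos L,&\kappa=1,\\ \cosh L,&\kappa=-1.\end{cases}
\end{equation}

\section{Degeneration of isoperiodic families}\label{sec:degeneration}

We would like to put $t=0$ in \eqref{eq:flat} and \eqref{eq:curved}. For real
velocities this gives nothing, since $b_j$ tends to infinity as the speed tends to
zero. We will show that all $b_j$ stay finite if the velocity tends instead to a
generic complex isotropic vector. In the Euclidean case, one type of mirror has to
be excluded.

For a polynomial $f$, denote by $f^{\rm top}$ its \emph{leading form}, that is, its
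homogeneous part of the highest degree. For $\kappa\ne0$, each mirror satisfies
$f^{\rm top}=f$.

\begin{definition}\label{def:circular}
A mirror $f$ in $\R^n$ is \emph{circular} if $f^{\rm top}$ is divisible by
$\ip xx$.
\end{definition}

Thus a mirror is circular if its complex projective closure contains the absolute,
which is the quadric $\ip xx=0$ in the hyperplane at infinity. For $n=2$, the
absolute consists of the two circular points.

\subsection{The isotropic member of a family}\label{sec:isotropic}

Throughout this subsection, we fix an isoperiodic family. If $\kappa=0$, we assume
that no mirror is circular.

The vertex $x_j$ moves in one connected component $\Sigma_j$ of the set of regular
points. This is a connected real-analytic manifold of dimension $n-1$, contained in
a single mirror $f_j$. Its Zariski closure $\Gamma_j\subset X$ is therefore an
irreducible complex variety of dimension $n-1$. The vector bundle
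$$
P_j=\{(x,v)\ :\ x\in\Gamma_j,\ v\in T_x\}
$$
is irreducible of dimension $2n-1$, and $U$ is Zariski dense in $P_0$.

\begin{definition}
Let $\Bbbk$ be a field containing $\C$. A $\Bbbk$-point $(x,v)$ of $P_j$ is a
\emph{generic isotropic pair} if $\ip vv=0$ and the field $\C(x,v)$ has
transcendence degree $2n-2$ over $\C$.
\end{definition}

Note that $2n-2$ is the largest transcendence degree compatible with $\ip vv=0$.

\begin{lemma}\label{lem:generic}
Let $(x,v)$ be a generic isotropic pair in $P_j$. Then:
\begin{itemize}
\item[(i)] $\ip{\nabla f_j(x)}{\nabla f_j(x)}\ne0$;
\item[(ii)] $f^{\rm top}(v)\ne0$ for every mirror $f$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The isotropic cone in $T_x$ has dimension $n-1$. Hence $\C(x)$ has
transcendence degree $n-1$, so $x$ is a generic point of $\Gamma_j$. The polynomial
$\ip{\nabla f_j}{\nabla f_j}$ is positive on $\Sigma_j$, so it does not vanish
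at $x$.

(ii) Let $\kappa=0$. Since $\dim\Gamma_j=n-1$, the field $\C(v)$ has transcendence
degree at least $n-1$. So $v$ is a generic point of a component of the cone
$\ip vv=0$ in $\C^n$. That cone is irreducible for $n\ge3$, and consists of two
conjugate lines for $n=2$. In both cases, a real polynomial that vanishes at $v$ is
divisible by the quadratic form. This is not so for $f^{\rm top}$.

Let $\kappa\ne0$. The cone $\ip vv=0$ in $\C^{n+1}$ is irreducible of dimension
$n$, and $f$ is not divisible by the quadratic form. So it is enough to show that
$\C(v)$ has transcendence degree $n$. Suppose that the degree is smaller. Then $x$
has transcendence degree $n-1$ over $\C(v)$, so it is a generic point of $\Gamma_j$
over that field. Since $\ip xv=0$, the whole of $\Gamma_j$ lies in $v^\perp$.

We have $v\ne0$, because $2n-2>n-1$. The real linear span of $\Sigma_j$ has
dimension at least $n$, since it contains the cone over $\Sigma_j$. Therefore
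$\Sigma_j$ spans $v^\perp$, and $v$ is a multiple of a non-zero real vector
orthogonal to $\Sigma_j$. Such a vector is tangent to $\X$ at the points of
$\Sigma_j$, so its square is positive. This contradicts $\ip vv=0$.
\end{proof}

Let $K$ be the field of fractions of the ring of complex-valued real-analytic
functions on $U$. It contains $t$, $a_j$, $b_j$, and the coordinates of $x_j$,
$v_j$, $w_j$. The coordinates of $x_0$ and $v_0$ generate a copy of the function
field of $P_0$.

We pass to the limit by means of a valuation, and use two facts from algebra, see
\cite[\S10]{Mat}. Every local subring of a field is dominated by a valuation ring of
that field, and every valuation ring is integrally closed.

\begin{proposition}\label{prop:valuation}
There is a valuation ring $\OO$ of $K$, containing $\C$, such that $t$ lies in its
maximal ideal and $a_j,b_j\in\OO$ for all $j$. The residue of each $a_j$ is
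$\pm1$.
\end{proposition}
\begin{proof}
Let $Y$ be an irreducible component of the hypersurface $\ip vv=0$ in $P_0$, and let
$\OO$ be a valuation ring of $K$ that dominates the local ring of $P_0$ at the
generic point of $Y$. We denote residues by bars, so that $\bar t=0$. We prove by
induction on $j$:
\begin{itemize}
\item[$(*)_j$] the coordinates of $x_j$ and $v_j$ lie in $\OO$, and
$(\bar x_j,\bar v_j)$ is a generic isotropic pair in $P_j$.
\end{itemize}
The pair $(\bar x_0,\bar v_0)$ is the generic point of $Y$, so $(*)_0$ holds. Assume
$(*)_j$ for some $j<k$.

\emph{Step 1: The next vertex stays finite.} By Lemma \ref{lem:generic}(ii),
$f_{j+1}^{\rm top}(v_j)$ is a unit of $\OO$. This unit is the leading coefficient of
the polynomial
$$
p(s)=f_{j+1}(x_j+sv_j)\in\OO[s],
$$
so every root of $p$ in $K$ belongs to $\OO$.

If $\kappa=0$, then $a_j=1$ and $p(b_j)=0$, so $b_j\in\OO$.

If $\kappa\ne0$, then $f_{j+1}$ is homogeneous and $f_{j+1}(a_jx_j+b_jv_j)=0$. The
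equality $a_j=0$ would give $b_j=0$, contrary to \eqref{eq:flight}. Thus
$s=b_j/a_j$ is a root of $p$, and $s\in\OO$. From $a_j^2(1+\kappa ts^2)=1$ we get
$a_j\in\OO$ and $\bar a_j=\pm1$, and then $b_j=a_js\in\OO$.

In both cases, the coordinates of $x_{j+1}$ and $w_j$ lie in $\OO$, by
\eqref{eq:flight}.

\emph{Step 2: The arriving pair is generic.} The reduction of \eqref{eq:flight}
gives
$$
\bar v_j=\bar a_j\bar w_j,\qquad
\bar x_j=\bar a_j\bar x_{j+1}-\bar b_j\bar w_j .
$$
Hence $\bar b_j$ is a root of the polynomial
$f_j(\bar a_j\bar x_{j+1}-s\bar w_j)$ in $s$. Its leading coefficient is
$\pm f_j^{\rm top}(\bar v_j)$, which is not zero by Lemma \ref{lem:generic}(ii).
So $\bar b_j$, $\bar x_j$, and $\bar v_j$ are algebraic over
$\C(\bar x_{j+1},\bar w_j)$, and this field has transcendence degree at least
$2n-2$. Since $\ip{\bar w_j}{\bar w_j}=\bar t=0$, the pair
$(\bar x_{j+1},\bar w_j)$ is a generic isotropic pair in $P_{j+1}$.

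\emph{Step 3: The reflected pair is generic.} By Lemma \ref{lem:generic}(i), the
denominator in \eqref{eq:reflection} is a unit of $\OO$. So the coordinates of
$v_{j+1}$ lie in $\OO$, and $\bar v_{j+1}$ is the image of $\bar w_j$ under a linear
involution defined over $\C(\bar x_{j+1})$. Thus
$\C(\bar x_{j+1},\bar v_{j+1})=\C(\bar x_{j+1},\bar w_j)$, and $(*)_{j+1}$ follows.

The assertions about $a_j$ and $b_j$ were obtained in Step 1.
\end{proof}

\subsection{Hyperbolic space and the sphere}

\begin{proposition}\label{prop:curved}
The perimeter of an isoperiodic family satisfies $L=0$ if $\kappa=-1$, and
$L\in\pi\mathbb{Z}$ if $\kappa=1$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:constant}, the entry $A$ in \eqref{eq:curved} is a constant, so it
equals its own residue. By Proposition \ref{prop:valuation}, each factor in
\eqref{eq:curved} has entries in $\OO$ and reduces to an upper triangular matrix
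with diagonal entries $\pm1$. Hence $A=\pm1$.
\end{proof}

Applying Lemma \ref{lem:measure} for each $k$, with $W=\{L>0\}$ or
$W=\{L\notin\pi\mathbb{Z}\}$, we obtain the following two theorems.

\begin{theorem}\label{th:hyperbolic}
In every piecewise algebraic table in $\mathbb{H}^n$, periodic billiard
trajectories form a set of measure zero.
\end{theorem}

\begin{theorem}\label{th:sphere}
In every piecewise algebraic table in $\mathbb{S}^n$, periodic billiard
trajectories whose length is not a multiple of $\pi$ form a set of measure zero.
\end{theorem}

\begin{remark}
The exception in Theorem \ref{th:sphere} is necessary. Almost every trajectory
in an octant of $\mathbb{S}^2$ closes after length $\pi$, since the product of the
reflections in its three sides is the antipodal map.
\end{remark}

\subsection{Euclidean space}

\begin{proposition}\label{prop:flat}
If $\kappa=0$ and no mirror is circular, then every isoperiodic family has perimeter
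zero.
\end{proposition}
\begin{proof}
By Proposition \ref{prop:valuation}, the right-hand side of \eqref{eq:flat} lies in
the maximal ideal of $\OO$. The left-hand side is a constant, so it is zero.
\end{proof}

The leading form of $F$ is the product of the leading forms of the mirrors. So Lemma
\ref{lem:measure} gives:

\begin{theorem}\label{th:euclid}
Let $\Omega\subset\R^n$ be a piecewise algebraic table with boundary contained in
$F=0$. If $F^{\rm top}$ is not divisible by $\ip xx$, then periodic billiard
trajectories in $\Omega$ form a set of measure zero.
\end{theorem}

\begin{corollary}\label{cor:affine}
Let $\Omega\subset\R^n$ be any piecewise algebraic table. Ivrii's conjecture holds
for all images of $\Omega$ under invertible affine maps, except possibly for those
in at most $\frac12\deg F$ similarity classes.
\end{corollary}
\begin{proof}
Theorem \ref{th:euclid} applies to the image of $\Omega$ under $x\mapsto Bx+c$,
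unless the form $\ip{Bx}{Bx}$ divides $F^{\rm top}$. Positive definite quadratic
forms are irreducible over $\R$, so at most $\frac12\deg F$ of them, up to
proportionality, divide $F^{\rm top}$. Proportional forms give similar images.
\end{proof}

\section{What happens if a mirror is circular?}\label{sec:circular}

An isotropic line meets a circular mirror at infinity. So a vertex may escape as $t$
tends to zero, and Step 1 in the proof of Proposition \ref{prop:valuation} breaks
down. In this section $\X=\R^2$, and we overcome this difficulty for two classes of
mirrors. Coordinates of vectors are denoted by upper indices.

\subsection{Circles}

We no longer try to keep the vertices finite. We show instead that they expand in
integer powers of $t$, which is incompatible with \eqref{eq:flat} unless $L=0$.

\begin{proposition}\label{prop:circles}
If every mirror is a line or a circle, then every isoperiodic family has perimeter
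zero.
\end{proposition}
\begin{proof}
Put
$$
\xi_j=v_j^1+iv_j^2=\sqrt t\,e^{i\theta_j},\qquad M_j=\det(x_j,v_j).
$$
Since $v_0$ is transversal to the mirror, we may shrink $U$ so that
$(M_0,\theta_0,t)$ are coordinates on it. Denote $D_1=\partial/\partial M_0$ and
$D_2=\partial/\partial\theta_0$. For fixed $t$, reflection in a curve preserves the
area form $dM\wedge d\theta$ on the space of oriented lines, see
\cite[Chapter 3]{Tab}. Therefore the relation
\begin{equation}\label{eq:area}
D_1M\cdot D_2\xi_j-D_2M\cdot D_1\xi_j=i\xi_j
\end{equation}
holds for $M=M_j$. It also holds for $M=M_j-\det(c,v_j)$, for any fixed point $c$,
because $\det(c,v_j)$ is a function of $\xi_j$ and $t$.

Consider the following fields of functions on $U$:
$$
K_0=\C(M_0,\xi_0,t),\qquad K_j=K_0(x_1,\dots,x_j),\quad 1\le j\le k.
$$
The generators of $K_0$ are algebraically independent, and
$v_0^1-iv_0^2=t/\xi_0$. By \eqref{eq:reflection}, $K_j$ contains $M_j$ and the
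coordinates of $v_j$.

The point $x_{j+1}$ lies on the line $\det(x,v_j)=M_j$. If its mirror is a line,
then $K_{j+1}=K_j$. If its mirror is the circle with centre $c$ and radius $r$, then
$K_{j+1}=K_j(\tau)$, where $\tau=\ip{x_{j+1}-c}{v_j}$. Lagrange's identity gives
\begin{equation}\label{eq:tau}
\tau^2=r^2t-M^2,\qquad M=M_j-\det(c,v_j).
\end{equation}
In particular, all $K_j$ are algebraic over $K_0$, so they are stable under $D_1$
and $D_2$.

Let $\Bbbk$ be an algebraic closure of $\C(M_0,\xi_0)$, and let $\ord$ denote the
order in $t$ on the field $\Bbbk((t))$ of formal Laurent series. The derivations
$D_1=\partial/\partial M_0$ and $D_2=i\xi_0\,\partial/\partial\xi_0$ extend to
$\Bbbk$, and then coefficientwise to $\Bbbk((t))$. They do not decrease $\ord$.

We claim that the inclusion $K_0\subset\Bbbk((t))$ extends to each $K_j$. Suppose
that it has been extended to $K_j$, and that the next mirror is a circle. The
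embedding commutes with $D_1$ and $D_2$, because in characteristic zero derivations
extend uniquely to algebraic extensions. So \eqref{eq:area} holds in $\Bbbk((t))$,
with $M$ as in \eqref{eq:tau}. It implies $M\ne0$ and
$$
\ord\xi_j\ge\ord M+\ord\xi_j,
$$
that is, $\ord M\le0$. Hence $r^2t-M^2$ has the even order $2\ord M$, and it is a
square in $\Bbbk((t))$. Thus the embedding extends to $K_{j+1}$, which proves the
claim.

Since $x_k=x_0$, the field $K_k$ contains all $b_j=\ip{x_{j+1}-x_j}{v_j}/t$. If the
constant $L$ were not zero, the left-hand side of \eqref{eq:flat} would have order
zero, while the right-hand side would have odd order.
\end{proof}

Together with Lemma \ref{lem:measure}, this proves:

\begin{theorem}\label{th:circles}
In every planar table bounded by finitely many segments and circular arcs, periodic
billiard trajectories form a set of measure zero.
\end{theorem}

\subsection{Curves of large class}

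Let $z=x^1+ix^2$ and $z^*=x^1-ix^2$. For a curved mirror of degree $d$ that
contains regular points, denote by $g$ the degree of its Gauss map, that is, of the
function $m=dz/dz^*$ on the normalisation of the complex projective curve.

When $g$ is large, it is enough to count the members of a one-parameter family that
have a vertex at infinity. Degree estimates of this kind are familiar in the theory
of discrete equations, see \cite{Hal}.

\begin{theorem}\label{th:class}
Suppose that every curved mirror of a piecewise algebraic planar table satisfies
$g\ge2d$. Then periodic billiard trajectories form a set of measure zero.
\end{theorem}
\begin{proof}
Otherwise, by Lemma \ref{lem:measure}, there is an isoperiodic family with all
$\ell_j>0$. Fix an interior point $y_0$ of the first side of one of its polygons.
All rays that leave $y_0$ in a direction $\theta$ close to that of this side return
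to $y_0$ after $k$ reflections.

Unfold the reflections in straight mirrors. We obtain polygonal lines
$y_0y_1\dots y_{q+1}$, depending on $\theta$, with the following properties. The
points $y_0$ and $y_{q+1}$ are fixed, consecutive vertices are distinct, and the
first side has direction $\theta$. For $1\le j\le q$, the law of reflection holds at
$y_j$ with respect to a fixed curve congruent to a curved mirror.

The coordinates of all $y_j$ are algebraic functions of $e^{i\theta}$, so they are
meromorphic functions on one compact Riemann surface. Let $E_j$ be the smallest
effective divisor that bounds the poles of both coordinates of $y_j$, and let
$h_j=\deg E_j$. Then $h_j=0$ exactly when $y_j$ is constant. The function
$$
\sigma_j=\frac{z(y_{j+1})-z(y_j)}{z^*(y_{j+1})-z^*(y_j)}
$$
is a quotient of two functions with poles bounded by $E_j+E_{j+1}$. Hence
$\deg\sigma_j\le h_j+h_{j+1}$.

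For real $\theta$, we have $\sigma_j=e^{2i\varphi_j}$ and $m(y_j)=e^{2i\psi_j}$,
where $\varphi_j$ is the direction of the side $y_jy_{j+1}$ and $\psi_j$ is the
direction of the tangent at $y_j$. So the law of reflection gives
$$
\sigma_{j-1}\sigma_j=m(y_j)^2,\qquad 1\le j\le q.
$$
Let $e\ge0$ be the degree of $y_j$ as a map to the normalisation of its curve. Then
$h_j=ed$ and $\deg m(y_j)=eg$, so
$$
4h_j\le2eg\le\deg\sigma_{j-1}+\deg\sigma_j\le h_{j-1}+2h_j+h_{j+1}.
$$
Thus the non-negative sequence $h_0,\dots,h_{q+1}$ is convex. It vanishes at both
ends, so it vanishes identically. In particular, $y_1$ is constant. This is
impossible, since the direction of $y_0y_1$ varies.
\end{proof}

\begin{corollary}\label{cor:smooth}
Let $\Gamma$ be a real plane algebraic curve of any degree, whose complex projective
closure is non-singular. Ivrii's conjecture holds for every table whose boundary
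lies in the union of $\Gamma$ and finitely many lines.
\end{corollary}
\begin{proof}
If $\Gamma$ is not circular, apply Theorem \ref{th:euclid}. If it is a circular
conic, apply Theorem \ref{th:circles}.

Now let $\Gamma$ be circular of degree $d\ge3$, with $\nu$ distinct points at
infinity. The divisors of $dz$ and $dz^*$ have degree $d(d-3)$. These forms have no
common zeros, and the smallest divisor that bounds the poles of both has degree
$d+\nu$. Hence $g=d(d-2)+\nu$. For $d\ge4$, this is at least $2d$. For $d=3$, the
points at infinity are the two circular points and one real point, so $g=6=2d$. Thus
Theorem \ref{th:class} applies.
\end{proof}

\begin{remark}\label{rem:open}
We do not prove the conjecture for all Euclidean tables with circular mirrors. For
example, our theorems do not cover spherical mirrors for $n\ge3$, or planar tables
that have both circular and non-circular conics among their mirrors. After a vertex
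has escaped to infinity, the limiting isotropic line need not be generic. It may
touch the next mirror, and then half-integer powers of $t$ can appear.
\end{remark}

\section{View towards spectral asymptotics and invisibility}\label{sec:applications}

\subsection{The two-term Weyl law}

Let $\overline\Omega$ be a compact $n$-dimensional Riemannian manifold with
$C^\infty$ boundary. Denote by $\mathcal N_-(\lambda)$ and $\mathcal N_+(\lambda)$
the numbers of eigenvalues less than $\lambda^2$ of its Dirichlet and Neumann
Laplacians, and by $\omega_n$ the volume of the unit ball in $\R^n$.

\begin{theorem}[\cite{Ivr}]\label{th:ivrii}
If periodic billiard trajectories in $\Omega$ form a set of measure zero, then, as
$\lambda\to\infty$,
\begin{equation}\label{eq:weyl}
\mathcal N_\pm(\lambda)=\frac{\omega_n\vol(\Omega)}{(2\pi)^n}\,\lambda^n
\pm\frac{\omega_{n-1}\vol(\partial\Omega)}{4(2\pi)^{n-1}}\,\lambda^{n-1}
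+o(\lambda^{n-1}).
\end{equation}
\end{theorem}

Theorems \ref{th:hyperbolic} and \ref{th:euclid} and Corollary \ref{cor:smooth}
supply its hypothesis without any convexity assumption.

\begin{corollary}\label{cor:weyl}
The asymptotic formula \eqref{eq:weyl} holds for a bounded domain $\Omega$ with
$C^\infty$ boundary in each of the following cases:
\begin{itemize}
\item $\Omega\subset\mathbb{H}^n$ is semialgebraic;
\item $\Omega\subset\R^n$, and $\partial\Omega$ lies in the zero set of a polynomial
whose leading form is not divisible by $\ip xx$;
\item $\Omega\subset\R^2$, and $\partial\Omega$ lies in an algebraic curve with
non-singular complex projective closure.
\end{itemize}
\end{corollary}

\subsection{Invisible rays}

Consider the billiard outside a bounded body in $\R^n$. An oriented line is
\emph{invisible} if the ray coming from infinity along it is reflected a finite
positive number of times, and then leaves along the same oriented line. Plakhov
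conjectured that invisible lines always form a set of measure zero, see \cite{Pla}.
Its connection with Ivrii's conjecture is used in \cite{Glu1}.

\begin{theorem}\label{th:invisible}
Suppose that the exterior of a body in $\R^n$ is a piecewise algebraic table.
Suppose also that no mirror is circular, or that $n=2$ and all mirrors are lines and
circles. Then invisible lines form a set of measure zero.
\end{theorem}
\begin{proof}
Let a ray along an invisible line be reflected at $x_0,\dots,x_{k-1}$. A reflection
changes the direction, so $k\ge2$. Join $x_{k-1}$ to $x_0$ along the invisible line,
by a side whose signed length $\ell_{k-1}$ may have any sign. This gives a billiard
polygon in the sense of Definition \ref{def:polygon}.

Let $u_j=v_j/\sqrt t$. Since $\sum_j\ell_ju_j=0$, we have
$$
L=\sum_{j=0}^{k-2}\ell_j\big(1-\ip{u_j}{u_{k-1}}\big).
$$
Here $\ell_0,\dots,\ell_{k-2}$ are positive and $u_0\ne u_{k-1}$, so $L>0$. By
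Propositions \ref{prop:flat} and \ref{prop:circles}, no isoperiodic family has
positive perimeter. By Lemma \ref{lem:measure}, the pairs $(x_0,v_0)$ obtained in
this way form a set of measure zero, and so do the corresponding incoming lines.
\end{proof}

\end{document}
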